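\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\Hcris}{H^1_{\mathrm{cris}}}
\newcommand{\HMW}{H^1_{\mathrm{MW}}}
\newcommand{\tO}{\widetilde{O}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Jac}{Jac}
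\DeclareMathOperator{\Spec}{Spec}

\title[Crystalline cohomology in quasi-quadratic time]{Crystalline cohomology and zeta functions of arbitrary curves in quasi-quadratic time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a deterministic algorithm that computes the zeta function of any curve over $\FF_{p^a}$, given by a possibly singular plane model of degree $d$, in time $(pd)^{O(1)}a^{2+\varepsilon}$. More generally, it computes the Dieudonn\'e module of the $p^n$-torsion of the Jacobian in time $(pd)^{O(1)}(a(a+n))^{1+\varepsilon}$. A variant runs in time $p^{1/2}(dan\log p)^{O(1)}$. The curve need not be ordinary, and no smooth lift to characteristic zero is required. The main tool is a way to read off a cohomology class from a few Taylor coefficients of a formal primitive, which replaces the usual reduction of poles.

2020 MSC primary: 11G20, 11Y16, 14F30, 14Q05. Secondary: 14G10, 14L05.
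\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a finite field with $q=p^a$ elements and let $X$ be a smooth, projective, geometrically connected curve of genus $g$ over $k$. When $p$ is small, the fastest methods for finding the zeta function of $X$ compute the matrix of Frobenius on $p$-adic cohomology. For fixed $p$ and $g$ this matrix is needed to $O(a)$ digits, each of which is an element of $k$, so its size is quadratic in $a$. For elliptic curves, Satoh \cite{Satoh} gave an algorithm whose running time is quasi-cubic in $a$, and Harley \cite{Harley} reduced this to quasi-quadratic. One would like to do the same for every curve, in time polynomial in the genus.

Several special cases are known. Lercier and Lubicz \cite{LL} and Carls and Lubicz \cite{CL} obtain quasi-quadratic algorithms from canonical lifts. These need the Jacobian to be ordinary, and they are exponential in $g$. Hubrechts \cite{Hub08} obtains a subcubic algorithm for hyperelliptic curves lying in a one-parameter family defined over a small field. On the other hand, Kedlaya's algorithm \cite{Kedlaya} and its extensions \cite{DV,CDV,Tuitman} are polynomial in $g$ but cubic in $a$. They also require a lift of the curve to characteristic zero with good reduction, and finding a suitable lift is a problem in its own right (see \cite{CT,CV} for curves of small genus or gonality). The methods of Lauder and Wan \cite{LW} and of Harvey \cite{Harvey15,Kyng} apply to every curve. Their exponent of $a$ is larger than three, and they do not produce the cohomology. In this article we give a quasi-quadratic algorithm for all curves.

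Write $W$ for the Witt vectors of $k$ and $\sigma$ for the Frobenius automorphism of $W$. Recall that $\Hcris(X/W)$ is a free $W$-module of rank $2g$, with a $\sigma$-linear operator $F$ and a $\sigma^{-1}$-linear operator $V$ satisfying $FV=VF=p$. Its reduction modulo $p^n$ is the Dieudonn\'e module of $\Jac(X)[p^n]$, and the numerator of the zeta function is $\det(1-TF^a)$.

Our input is a monic irreducible polynomial over $\FF_p$ defining $k$, together with an absolutely irreducible polynomial $\bar P\in k[x,y]$ of degree $d$. The curve $X$ is the smooth projective model of $\bar P=0$. Running times are measured in bit operations, and $\varepsilon>0$ is an arbitrary fixed number.

\begin{theorem}\label{thmA}
There is a deterministic algorithm which, given $k$, $\bar P$ and $n\geq1$, computes modulo $p^n$ the matrices of $F$ and $V$ in a basis of $\Hcris(X/W)$, in time
\[
(pd)^{O(1)}\bigl(a(a+n)\bigr)^{1+\varepsilon}.
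\]
\end{theorem}

For fixed $p$ and $d$ and for $n\geq a$, this is quasi-linear in the size of the output. There is no hypothesis on $p$, on the singularities of the plane model, or on the ramification of its projections.

\begin{corollary}\label{cor:zeta}
The zeta function of $X$ and the invariant factors of the group $\Jac(X)(k)[p^\infty]$ can be computed deterministically in time $(pd)^{O(1)}a^{2+\varepsilon}$.
\end{corollary}

The same method can be arranged to save on the characteristic instead.

\begin{theorem}\label{thmB}
The matrices in Theorem~\ref{thmA} can be computed deterministically in time
\[
p^{1/2}(dan\log p)^{O(1)}.
\]
\end{theorem}

\begin{remark}
For hyperelliptic curves, the exponent $1/2$ is due to Bostan, Gaudry and Schost \cite{BGS} for the Cartier operator and to Harvey \cite{Harvey07} for the Frobenius matrix. For the zeta function alone it is known in general \cite{Harvey15}. Taking $n=1$ in Theorem~\ref{thmB} gives the Ekedahl-Oort type of any curve.
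\end{remark}

\subsection{Structure of the paper}

We lift the equation $\bar P$ with no regard for its singularities, so the lifted curve usually has larger genus than $X$. This still lifts an open subset $U\subset X$. In Section~\ref{sec:lattice} we glue discs onto the lift of $U$ and use the enhanced differentials of Booher, Groen and Kramer-Miller \cite{BGK} to find an integral lattice in the Monsky--Washnitzer cohomology of $U$. Only $O(\log d)$ digits of the gluing data are ever computed. (Local expansions are also used, in a different way and at full precision, in \cite{BEJ}.)

The Frobenius pullback of a differential has $\Omega(n)$ terms modulo $p^n$ in general, so writing it down already costs about $an^2$. In Section~\ref{sec:windows} we show that its class is determined by $d^{O(1)}$ Taylor coefficients of a formal primitive. This is in the spirit of Katz's reconstruction of unit-root crystals from expansion coefficients \cite{Katz}, but it sees all slopes and uses coefficients whose index is linear in $n$.

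These coefficients satisfy linear recurrences. In Section~\ref{sec:fast} we evaluate them with the methods of Chudnovsky and Chudnovsky \cite{CC88,CC90}. For Theorem~\ref{thmA} this requires lifts of small height, and $\sigma$ does not preserve small height. In Section~\ref{sec:transport} we deal with this by parallel transport for the Gauss--Manin connection, as in Lauder's deformation method \cite{Lauder}. We move along a sequence of pencils of rapidly decreasing $p$-adic length, following the bit-burst method \cite{CC90,CMTV}. The main results are proved in Section~\ref{sec:proofs}.

\begin{remark}
We have not optimized the exponents of $p$ and $d$ in Theorem~\ref{thmA}, and the algorithms have not been implemented. They do not compute the polarization.
\end{remark}

\section{Plane models and integral cohomology}\label{sec:lattice}

Let $K$ be the fraction field of $W$ and $v$ its valuation. The notation $\tO$ hides logarithmic factors. A ring operation in $W/p^n$ takes time $\tO(an\log p)$. We compute Smith normal forms over $W/p^n$, and hence solve linear systems, by pivoting on entries of least valuation.

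\subsection{Lifting the equation}

The case of a line is trivial. Otherwise we may assume that $\bar P$ is monic of degree $d\geq2$ in $y$, has total degree $d$, and satisfies $\bar P_y\neq0$. Indeed, $\bar P$ is not a $p$-th power, so after exchanging the variables $\bar P_y\neq0$. Substituting $x+y^{d+1}$ for $x$ gives, up to a scalar, a polynomial of the required shape and of degree at most $d(d+1)$. Its derivative in $y$ is the image of $\bar P_y+(d+1)y^d\bar P_x$, which is nonzero because $\deg\bar P_y<d$.

\begin{definition}
A \emph{lift} of $\bar P$ is a polynomial $P\in W[x,y]$ of total degree $d$, monic of degree $d$ in $y$, that reduces to $\bar P$. Given a lift, put
\[
\delta=d(d-1),\qquad \Delta=\Res_y(P,P_y),\qquad R=W[x,y]/(P),\qquad A=R[1/\Delta].
\]
Let $R_m\subset R$ be the span of the monomials $x^iy^j$ with $j<d$ and $i+j\leq m$, and let $A_N=\Delta^{-N}R_{N(\delta+1)}$.
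\end{definition}

We have $\deg\Delta\leq\delta$ and $\bar\Delta\neq0$. The $A_N$ form an increasing multiplicative filtration of $A$, and $A/A_N$ is torsion free. The ring $A$ is finite \'etale over $W[x,1/\Delta]$, so $d/dx$ extends to a derivation $\partial$ of $A$. The B\'ezout identity for the resultant shows that $\Delta/P_y\in R_{\delta-d+1}$. Since $\partial y=-P_x/P_y$, it follows that
\begin{equation}\label{eq:degree}
\Delta\,\partial(R_m)\subseteq R_{m+\delta-1}.
\end{equation}

Let $U=\Spec A/pA$ and $S=X-U$. Both $g$ and $\deg S$ are $d^{O(1)}$. Throughout, $c=2g+1$.

\begin{definition}
Let $\hat A$ be the $p$-adic completion of $A$ and let $C$ be a positive integer. We say that $f\in\hat A$, or the differential $f\,dx$, has \emph{growth $C$} if $f\in A_{Cn}+p^n\hat A$ for all $n\geq1$.
\end{definition}

The elements having some growth form the weak completion $A^\dagger$, and
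\[
\HMW(U)=(A^\dagger dx/dA^\dagger)\otimes K.
\]
This space is functorial in $U$. In particular, any map between weak completions lifting the identity of $U$ induces the same identification of cohomology groups \cite{MW}. We write $[\eta]$ for the class of $\eta$.

\subsection{Local expansions}

For $s\in S$, let $k_s$ be the residue field, $W_s=W(k_s)$, and $t$ a uniformizer. Let $\cE_s$ be the $p$-adic completion of $W_s(\!(t)\!)$. Lift the expansion of $x$ at $s$ to an element of $W_s(\!(t)\!)$ with the same order. By Hensel's lemma this extends uniquely to a $W$-algebra map $\iota_s:\hat A\to\cE_s$ lifting the expansion map at $s$.

We say that $f\in\cE_s$, or $f\,dt$, has \emph{growth $C$} if for all $n\geq 1$ its reduction modulo $p^n$ has a pole of order at most $Cn$. Let $\cB_C\subset\cE_s$ be the complete local ring of power series over $W_s$ in $t$ and $p/t^C$. Then $f\in t^{-u}\cB_C$ if and only if, for every $n$, the pole of $f$ modulo $p^n$ has order at most $u+C(n-1)$. In particular, growth $C$ means $f\in t^{-C}\cB_C$, and growths add under multiplication.

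\begin{lemma}\label{l:hensel}
Let $H$ be a polynomial of degree at most $d$ with coefficients in $t^{-e}W_s[\![t]\!]$, where $e\geq1$. Let $f\in\cE_s$ be a root of $H$ with $\ord\bar f\geq-e$ and $\ord\bar H'(\bar f)\leq e$. Then $f$ has growth $(2d+4)e$.
\end{lemma}

\begin{proof}
Put $u=(d+1)e$, $C=2u+2e$ and $j=\ord\bar H'(\bar f)$. Lift $\bar f$ to $f_0\in t^{-e}W_s[\![t]\!]$. The Taylor coefficients $h_i$ of $H$ at $f_0$ lie in $t^{-u}W_s[\![t]\!]$, so $-u\leq j\leq e$. Moreover $p$ divides $h_0$, and $t^{-j}h_1$ is a unit of $\cB_C$. Thus
\[
t^{-u-2j}H(f_0+t^{u+j}Y)
\]
has coefficients in $\cB_C$, constant term divisible by $p/t^C$, and linear coefficient a unit. By Hensel's lemma it has a root in $(p/t^C)\cB_C$. As $f$ is the only root of $H$ lifting $\bar f$, we get $f\in t^{-e}\cB_C$.
\end{proof}

\begin{lemma}\label{l:growth}
There is an integer $C_0=d^{O(1)}$ with the following properties for all $f\in\hat A$.
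\begin{enumerate}[(i)]
\item If $f$ has growth $C$, then each $\iota_s(f)$ has growth $C_0C$.
\item If each $\iota_s(f)$ has growth $C$, then $f$ has growth $C_0C$.
\end{enumerate}
The same holds for differentials.
\end{lemma}

\begin{proof}
The orders at $s$ of $x$, $y$, $\bar P_y$, $\bar\Delta$ and $dx$ are $d^{O(1)}$ in absolute value. By Lemma~\ref{l:hensel}, the images of $x$, $y$ and $1/\Delta$ have growth $C_1=d^{O(1)}$, and so do $d\iota_s(x)/dt$ and its inverse. It is therefore enough to treat functions. Since $A_N$ is spanned by products of at most $N(\delta+2)$ of the elements $x,y,1/\Delta$, it maps into $t^{-N(\delta+2)C_1}\cB_{C_1}$. This gives (i).

For (ii), we first observe that any $u\in H^0(X,\cO(cS))$ lifts to $A_{c+1}$. Indeed, $\bar\Delta^cu$ is integral over $k[x]$, so $\bar\Delta^{c+1}u\in R/pR$. Over $x=\infty$ both $u/x^c$ and $y/x$ are integral, and the latter has discriminant $\pm\bar\Delta/x^\delta$. Hence $\bar\Delta^{c+1}u$ has total degree at most $(c+1)\delta+c$.

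Choose $u_i\in A_{c+1}$ lifting a basis of $H^0(X,\cO(cS))$. By (i), and since their poles modulo $p$ have order at most $c$, their expansions lie in $t^{-c}\cB_{C_2}$ for some $C_2=d^{O(1)}$. Let $m=\max(C,C_2)$. We construct $f_0=f,f_1,f_2,\ldots$ in $\hat A$ with
\[
\iota_s(f_n)\in t^{-cm(n+1)}\cB_{cm}\qquad\text{for all }s.
\]
Given $f_n$, its reduction lies in $H^0(X,\cO(cm(n+1)S))$. A line bundle of degree at least $2g+1$ is normally generated \cite{Mumford}, so $f_n$ is congruent modulo $p$ to a form $a_n$ of degree $m(n+1)$ in the $u_i$. Then $f_{n+1}=(f_n-a_n)/p$ has the required property. Now $f=\sum p^na_n$ with $a_n\in A_{(c+1)m(n+1)}$, so $f$ has growth $(c+1)m$.
\end{proof}

\subsection{The lattice}

We use the $\iota_s$ to lift all of $X$. Fix $n$, and regard the structure sheaf of $\Spec A/p^n$ as a sheaf on $U$. For a nonempty affine open $X'\subset X$, consider the map taking a section of this sheaf on $X'\cap U$ to its polar parts, under the $\iota_s$, at the points of $X'\cap S$. This is a map of flat $W/p^n$-modules that is surjective modulo $p$. Its kernel is therefore a flat $W/p^n$-algebra lifting $\cO_X(X')$.

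These kernels define a compatible system of lifts of $X$. By Grothendieck's existence theorem it comes from a smooth projective curve $\cX$ over $W$. The completed local ring of $\cX$ at $s$ is $W_s[\![t]\!]$, and the equations $t=0$ define a divisor $\cS$ that is \'etale over $W$. Let $\cU=\cX-\cS$. By Lemma~\ref{l:growth}(ii) we have $\cO(\cU)\subset A^\dagger$. The resulting map $\cO(\cU)^\dagger\to A^\dagger$ lifts the identity, so it identifies the two cohomology groups.

\begin{definition}
Let $\Lambda=H^1(\cX,\Omega^\bullet_{\cX/W}(\log\cS))$.
\end{definition}

The residue sequence shows that $\Lambda$ is free of rank $r=2g+\deg S-1$, and that it contains $H^1_{\mathrm{dR}}(\cX/W)=\Hcris(X/W)$ as a saturated submodule. By the comparison theorems of \cite{BC,Berthelot}, restriction of differentials gives an isomorphism $\Lambda\otimes K\simeq\HMW(U)$, and the inclusion of $\Hcris(X/W)$ is compatible with $F$. On the quotient of $\HMW(U)$ by $\Hcris(X/W)\otimes K$, the characteristic polynomial of $F^a$ is
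\begin{equation}\label{eq:chiS}
\chi_S(T)=(T-q)^{-1}\prod_{s\in S}(T^{\deg s}-q^{\deg s}).
\end{equation}

We describe $\Lambda$ with the pole order resolution of \cite[Proposition 2.7 and Theorem 2.9]{BGK}. Let $E$ be the module of $\omega\in H^0(\cX,\Omega^1((c+1)\cS))$ such that for each $s$ there is $f_s\in t^{-c}W_s[\![t]\!]$ for which $\iota_s(\omega)-df_s$ has at most a simple pole. Over $W$ the polar part of $f_s$ is determined by $\omega$. The sheaves $\cO(c\cS)$ and $\Omega^1((c+1)\cS)$ are acyclic, as are their quotients by $\cO$ and $\Omega^1(\cS)$. Taking global sections of this resolution gives
\begin{equation}\label{eq:enhanced}
\Lambda=E/dH^0(\cX,\cO(c\cS)).
\end{equation}

\begin{proposition}\label{p:integrate}
Put $\lambda(C)=\lceil\log_2(C_0C)\rceil+2$, and let $\eta$ be a differential of growth $C$.
\begin{enumerate}[(i)]
\item We have $p^{\lambda(C)}[\eta]\in\Lambda$.
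\item If $[\eta]=0$, then $p^{\lambda(C)}\eta=df$ for some $f\in A^\dagger$ of growth $d^{O(1)}C$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $\lambda=\lambda(C)$, $C'=C_0C$ and $\iota_s(\eta)=\sum_j\eta_jt^{-j-1}dt$. By Lemma~\ref{l:growth}(i) we have $v(\eta_j)\geq j/C'-1$. For $j\geq1$,
\[
v(j)\leq\log_2j\leq\log_2(2C')+j/(2C'),
\]
so $v(p^\lambda\eta_j/j)\geq j/(2C')$. Thus $f_s=-p^\lambda\sum_{j\geq1}\eta_jt^{-j}/j$ lies in $\cE_s$ and has growth $2C'$.

Since $H^1(\cX,\cO(c\cS))=0$, functions on $\cU$ realize all polar parts modulo $t^{-c}W_s[\![t]\!]$. Summing $p$-adically, we find $f\in\hat A$ with $\iota_s(f)-f_s\in t^{-c}W_s[\![t]\!]$ for all $s$. By Lemma~\ref{l:growth}(ii), $f$ has growth $d^{O(1)}C$. By construction $p^\lambda\eta-df\in E$, which proves (i).

If $[\eta]=0$, then \eqref{eq:enhanced} gives $p^\lambda\eta-df=dh$ with $h\in H^0(\cX,\cO(c\cS))$, because $\Lambda$ is torsion free. As $h$ has growth $C_0c$, this proves (ii).
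\end{proof}

\subsection{Computing a basis}

The points of $S$, and the first $d^{O(1)}$ terms of the expansions of $x$ and $y$ at them, can be found by the standard algorithms for integral closures in function fields \cite{Hess,Diem}. This takes $d^{O(1)}$ field operations, $p$-th powers and roots, and factorizations of polynomials of degree $d^{O(1)}$ over $k$. A polynomial of degree $m$ can be factored deterministically with $\tO(m^2+m^{3/2}a+m^{3/2}(ap)^{1/2})$ operations in $k$ \cite{GS}. The total time is thus $d^{O(1)}\tO(p^{1/2}a^2)$.

\begin{proposition}\label{p:basis}
In time $d^{O(1)}\tO(p^{1/2}a^2)$ we can find an integer $2\leq\kappa\leq d^{O(1)}$ and differentials $b_1,\ldots,b_r\in A_\kappa\,dx$ whose classes form a basis of $\Lambda$.
\end{proposition}

\begin{proof}
Let $M_0=H^0(\cX,\cO(c\cS))$ and $M_1=H^0(\cX,\Omega^1((c+1)\cS))$. Their elements have growth $C_3=C_0(c+1)$. Choose $n_0=O(\log d)$ such that, with $\kappa=C_3n_0$,
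\[
n_0>\log_2c+1\qquad\text{and}\qquad n_0>\lambda(\kappa(n_0+1)).
\]
Formation of $M_0$ and $M_1$ commutes with reduction modulo $p^{n_0}$. Their reductions are thus the submodules of $A_\kappa/p^{n_0}$ and $(A_\kappa/p^{n_0})dx$ defined by the vanishing of certain Laurent coefficients. We compute these coefficients by Newton iteration, to $t$-adic precision $d^{O(1)}$, and find both submodules by linear algebra.

The submodule $E\subset M_1$ is defined by the condition that the coefficient of $t^{-j-1}dt$ is divisible by $j$ for $1\leq j\leq c$. In particular $pE\supset p^{n_0}M_1$. We can therefore find the reductions modulo $p^{n_0}$ of differentials $\omega_1,\ldots,\omega_r\in E$ that give a basis of $\Lambda/p\Lambda=E/(pE+dM_0)$. Lift these reductions to $b_i\in A_\kappa\,dx$, taking all further digits to be zero.

The differential $b_i-\omega_i$ has growth $\kappa$. As each $A/A_N$ is torsion free, $p^{-n_0}(b_i-\omega_i)$ has growth $\kappa(n_0+1)$. Proposition~\ref{p:integrate}(i) gives $[b_i]-[\omega_i]\in p\Lambda$, so the $[b_i]$ form a basis of $\Lambda$.
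\end{proof}

\section{Cohomology classes from Taylor coefficients}\label{sec:windows}

From now on we assume that $\Delta(0)$ is a unit. We explain how to arrange this in Section~\ref{ss:setup}. The ring $R\otimes_{W[x]}W[\![x]\!]$ is then finite \'etale over $W[\![x]\!]$ and contains $\hat A$. It equals $Z[\![x]\!]$, where $Z\simeq R/xR$ is the kernel of $\partial$. Every $\eta\in\hat A\,dx$ has a unique \emph{formal primitive}
\[
{\textstyle\int}\eta\in R\otimes_{W[x]}K[\![x]\!]
\]
that is divisible by $x$. The other primitives differ from it by elements of $Z\otimes K$.

\begin{definition}
Let $N\geq\kappa$, and put $\ell=(N+1)(\delta+1)+1$ and $D=\delta+d$. For $f\in R\otimes_{W[x]}K[\![x]\!]$, write $\Delta^Nf=\sum_{i\geq0}\sum_{j<d}f_{i,j}x^iy^j$. The \emph{window} of $f$ is the vector
\[
w_N(f)=(f_{i,j})_{\ell\leq i<\ell+D,\ 0\leq j<d}\in K^{dD}.
\]
\end{definition}

Note that the length of the window does not depend on $N$. The next lemma says that overconvergent functions have small windows, and that a differential with a primitive whose window is small is close to being exact.

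\begin{lemma}\label{l:window}
Let $n\geq1$.
\begin{enumerate}[(i)]
\item If $f\in A_N+p^n\hat A$, then $w_N(f)\in p^nW^{dD}$.
\item Let $\eta\in(A_\kappa\otimes K)dx$. If $\eta$ has a primitive $f$ with $w_N(f)\in p^nW^{dD}$, then $[\eta]\in p^{n-\lambda(\ell+2D)}\Lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first part holds because elements of $\Delta^NA_N$ have degree less than $\ell$. For the second, consider the operator
\[
\theta(u)=\Delta^{N+1}\partial(u/\Delta^N)=\Delta\,\partial u-N\Delta'u.
\]
By \eqref{eq:degree} and the Leibniz rule, for $j<d$ the element $\theta(x^iy^j)$ lies in $R_{i+D-1}$, and all its terms have degree at least $i-1$ in $x$.

Let $u=\Delta^Nf$, and let $u_0$ be the sum of the terms of $u$ of degree less than $\ell+D$ in $x$. All terms of $\theta(u_0)-\theta(u)=-\theta(u-u_0)$ have degree at least $\ell+D-1$ in $x$. On the other hand, $\theta(u)=\Delta^{N+1}\eta/dx$ has degree less than $\ell$. So $\theta(u_0)-\theta(u)$ is the sum of the terms of $\theta(u_0)$ of degree at least $\ell+D-1$ in $x$. Only the monomials of $u_0$ with $i\geq\ell$ contribute to these terms, and their coefficients make up $w_N(f)$. Hence $\theta(u_0)-\theta(u)\in p^nR_{\ell+2D}$, and
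\[
d(u_0/\Delta^N)-\eta\in p^n\Delta^{-N-1}R_{\ell+2D}\,dx\subseteq p^nA_{\ell+2D}\,dx.
\]
Since $u_0/\Delta^N\in A\otimes K$, the claim follows from Proposition~\ref{p:integrate}(i).
\end{proof}

\begin{proposition}\label{p:recover}
Let $C\geq\kappa$ and $n\geq1$. There are explicit integers
\[
e=O(\log(dC)),\qquad n'=n+O(\log(dCn)),\qquad N=d^{O(1)}Cn'
\]
such that the following holds. For every differential $\eta$ of growth $C$, the linear system
\begin{equation}\label{eq:system}
p^e\,w_N({\textstyle\int}\eta)\equiv\sum_{i=1}^rc_i\,w_N({\textstyle\int}b_i)+w_N(z)\pmod{p^{n'}W^{dD}}
\end{equation}
has a solution with $c_i\in W$ and $z\in Z$. Every such solution satisfies
\[
[\eta]\equiv p^{-e}\sum_ic_i[b_i]\pmod{p^n\Lambda}.
\]
\end{proposition}

\begin{proof}
Let $e=2\lambda(C)$. Applying first part (i) and then part (ii) of Proposition~\ref{p:integrate}, we obtain
\[
p^e\eta-\sum_ic_i^0b_i=df,
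\]
with $c_i^0\in W$ and $f$ of growth $C'=d^{O(1)}C$. We may assume $C'\geq C$. Put $N=C'n'$. Then $f=p^e\int\eta-\sum c_i^0\int b_i-z^0$ for some $z^0\in Z$, and $(c^0,z^0)$ solves \eqref{eq:system} by Lemma~\ref{l:window}(i).

If $(c,z)$ is another solution, then $\sum(c_i-c_i^0)b_i$ has a primitive whose window lies in $p^{n'}W^{dD}$. By Lemma~\ref{l:window}(ii) its class lies in $p^{n'-\lambda(\ell+2D)}\Lambda$. It remains to choose $n'$ so that $n'\geq n+e+\lambda(\ell+2D)$. This is possible within the stated bound, since $\lambda(\ell+2D)=O(\log(dCn'))$.
\end{proof}

Integrating in $Z[\![x]\!]$ shows that the coefficients of \eqref{eq:system} have valuation at least $-\log_p(\ell+D)$. Once they are known, the system can be solved with $d^{O(1)}$ operations at precision $n'+O(\log\ell)$.

\section{Computing windows}\label{sec:fast}

\subsection{Lifts of small height}

Let $\mathsf m\in\Z[T]$ be the monic lift, with coefficients in $[0,p)$, of the polynomial defining $k$. Put $\fo=\Z[T]/(\mathsf m)$, so that $W=\fo\otimes\Z_p$. In the basis of powers of $T$, a single multiplication in $\fo$ can add about $a$ bits to each coordinate, which we cannot afford. We use instead the classical basis of the ring attached to a binary form \cite{BM}.

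For a Laurent series in $1/T$, write $[\,\cdot\,]_+$ for its polynomial part and $[\,\cdot\,]_-$ for the rest. The polynomials $[T^{-j}\mathsf m]_+$ with $1\leq j\leq a$ are monic of degrees $a-1,\ldots,0$, so they form a $\Z$-basis of $\fo$.

\begin{definition}
For $u\in\fo$, let $\|u\|$ be the sum of the absolute values of its coordinates in this basis. The \emph{height} of $u$ is
\[
h(u)=\log_2\bigl(2(a+1)p\cdot\max(1,\|u\|)\bigr).
\]
The height of a polynomial or matrix is the largest height of a coefficient.
\end{definition}

\begin{lemma}\label{l:height}
For $u,u'\in\fo$ we have $h(uu')\leq h(u)+h(u')$, and the product can be computed in time $\tO(a(h(u)+h(u')))$. If $u\neq0$ then $v(u)\leq h(u)$.
\end{lemma}

\begin{proof}
Encode the coordinates of $u$ as $\gamma=\sum_{j=1}^a\gamma_jT^{-j}$, and those of $u'$ as $\gamma'$. Then $u=[\mathsf m\gamma]_+$, so
\[
u/\mathsf m=\gamma-[\mathsf m\gamma]_-/\mathsf m=\gamma+O(T^{-a-1}).
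\]
Thus the coordinates of the class of any polynomial $f$ are the coefficients of $T^{-1},\ldots,T^{-a}$ in $f/\mathsf m$. Applying the displayed identity to $u$ and then to $u'$ gives
\[
uu'/\mathsf m=\gamma\,[\mathsf m\gamma']_+-[\mathsf m\gamma]_-\,\gamma'+O(T^{-a-2}).
\]
So the product costs four multiplications of integer polynomials, and $\|uu'\|\leq2(a+1)p\,\|u\|\,\|u'\|$. Finally, $p^{v(u)}$ divides every coordinate of $u$.
\end{proof}

The proof also shows that converting between the two bases modulo $p^n$ takes time $\tO(an\log p)$. We compute determinants and adjugates over $\fo$, and over polynomial rings over $\fo$ in a bounded number of variables, without divisions \cite{Berkowitz}. For a matrix of size and degree $d^{O(1)}$ and height $h$, Lemma~\ref{l:height} shows that the result has height $d^{O(1)}h$ and is obtained in time $d^{O(1)}\tO(ah)$.

\subsection{Linear recurrences}

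The next lemma combines the binary splitting and baby-step giant-step methods of \cite{CC88}.

\begin{lemma}\label{l:recurrence}
Let $\rho\in W[x]$ with $\rho(0)\neq0$, and let $M$ be a square matrix over $W[x]$. Let $b\geq2$ bound the size of $M$ and the degrees of $\rho$ and $M$. Suppose that a vector $Y=\sum Y_ix^i$ over $K[\![x]\!]$ satisfies $\rho Y'=MY$, with $Y_0$ integral. Put $n_1=n+2v(L!\,\rho(0)^L)$. Given $Y_0$ modulo $p^{n_1}$, we can compute $Y_L$ modulo $p^n$:
\begin{enumerate}[(i)]
\item in time $b^{O(1)}\tO(a(Lh+n\log p))$, if $\rho$ and $M$ are defined over $\fo$ and have height at most $h$;
\item with $b^{O(1)}\tO(L^{1/2})$ operations in $W/p^{n_1}$, in general.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathbf Y_i=(Y_i,\ldots,Y_{i-b})$, where terms of negative index are zero. Comparing coefficients of $x^i$ gives
\[
(i+1)\rho(0)\mathbf Y_{i+1}=B(i)\mathbf Y_i
\]
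for a matrix $B$ of polynomials of degree at most one in $i$. It suffices to compute $B(L-1)\cdots B(0)$ and $L!\,\rho(0)^L$ modulo $p^{n_1}$.

For (i), we multiply exactly over $\fo$ along a balanced binary tree. By Lemma~\ref{l:height} a product of $j$ factors has height $O(j(h+\log(bL)))$, so each of the $O(\log L)$ levels takes time $b^{O(1)}\tO(aLh)$. The final division is within the bound, because $n_1\log p=O(n\log p+L(h+\log L))$.

For (ii), let $j=\lfloor L^{1/2}\rfloor$. We compute the polynomial matrix $B(T+j-1)\cdots B(T)$ and evaluate it at $T=0,j,\ldots,(j-1)j$ by fast multipoint evaluation. We then multiply the results and the $O(j)$ remaining factors. The scalar is treated in the same way.
\end{proof}

\subsection{Frobenius pullbacks}

Let $Q$ be any lift of $\bar P^\sigma$, and write $\Delta_Q$, $A_Q$ and $Z_Q$ for the associated objects. We have $\bar Q(x^p,y^p)=\bar P^p$ and $\bar\Delta_Q(x^p)=\bar\Delta^p$. Hence there is a unique $W$-algebra map
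\[
\varphi:A_Q\to\hat A,\qquad\varphi(x)=x^p,\qquad\varphi(y)\equiv y^p\pmod p.
\]
It lifts the relative Frobenius $U\to U^\sigma$. For each monomial $\mu=x^iy^j$ with $j<d$ and $i+j\leq\kappa(\delta+1)$, put
\[
\omega_\mu^Q=\mu\,dx/\Delta_Q^\kappa.
\]
We define $\omega_\mu^P$ likewise, so that the $b_i$ are $W$-linear combinations of the $\omega_\mu^P$.

\begin{lemma}\label{l:frobgrowth}
The differentials $\varphi(\omega_\mu^Q)$ have growth $p\,d^{O(1)}$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{l:hensel}, with $e=p\,d^{O(1)}$, to $Q(\iota_s(x)^p,Y)$ and to $\Delta_Q(\iota_s(x)^p)Y-1$. It shows that the expansions of $\varphi(y)$ and $\varphi(1/\Delta_Q)$ have growth $p\,d^{O(1)}$. The same is true of $x^p$ and $d(x^p)$. Now use that growths add, and Lemma~\ref{l:growth}(ii).
\end{proof}

\begin{proposition}\label{p:pullback}
The coordinates of the classes $[\varphi(\omega_\mu^Q)]$ in the basis $[b_i]$ have valuation at least $-O(\log(pd))$. They can be computed modulo $p^n$:
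\begin{enumerate}[(i)]
\item in time $(pd)^{O(1)}\tO(anh)$, if $P$ and $Q$ are defined over $\fo$ and have height at most $h$;
\item in time $p^{1/2}(dan\log p)^{O(1)}$, given $P$ and $Q$ to $(dn\log p)^{O(1)}$ digits.
\end{enumerate}
\end{proposition}

\begin{proof}
The first claim follows from Lemma~\ref{l:frobgrowth} and Proposition~\ref{p:integrate}(i). For the others we apply Proposition~\ref{p:recover} with $C=p\,d^{O(1)}$, so that $\ell=p\,d^{O(1)}n'$. We must compute the windows in \eqref{eq:system}.

In the coordinates given by $1,y,\ldots,y^{d-1}$, the derivation $\partial$ is $d/dx$ plus a matrix of polynomials divided by $\Delta$. For $z\in Z$, the element $\Delta^Nz$ is killed by $\partial-N\Delta'/\Delta$. Also,
\[
(\partial-N\Delta'/\Delta)\bigl(\Delta^N{\textstyle\int}\omega_\mu^P\bigr)=\mu\Delta^{N-\kappa},\qquad(\Delta^{N-\kappa})'=(N-\kappa)(\Delta'/\Delta)\Delta^{N-\kappa}.
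\]
These are systems as in Lemma~\ref{l:recurrence}, with $\rho=\Delta$ and $b=d^{O(1)}$. In case (i) their height is $d^{O(1)}(h+\log N)$. In case (ii) the precision $n_1$ is $(dn\log p)^{O(1)}$, because $v(L!)\leq L/(p-1)$. So in both cases the right side of \eqref{eq:system} can be computed in the stated time.

It remains to compute the window of $\int\varphi(\omega_\mu^Q)$. In case (i), put $\Delta_1(x)=\Delta_Q(x^p)$ and $\Phi_j=\Delta^N\Delta_1^{-\kappa}\varphi(y^j)$ for $j<d$. Write $\Delta_Q\partial(y^j)=\sum_lM_{j,l}(x)y^l$ in $A_Q$. For $\mu=x^iy^j$, the chain rule gives
\begin{align*}
\partial\Phi_j&=\Bigl(N\frac{\Delta'}{\Delta}-\kappa\frac{\Delta_1'}{\Delta_1}\Bigr)\Phi_j+\frac{px^{p-1}}{\Delta_1}\sum_lM_{j,l}(x^p)\Phi_l,\\
\Bigl(\partial-N\frac{\Delta'}{\Delta}\Bigr)\bigl(\Delta^N{\textstyle\int}\varphi(\omega_\mu^Q)\bigr)&=px^{pi+p-1}\Phi_j.
\end{align*}
In coordinates this is a system with $\rho=\Delta\Delta_1$, with $b=(pd)^{O(1)}$, and of height $d^{O(1)}(h+\log N)$. Note that $\rho(0)$ is a unit. The initial values are determined by the root of $Q(0,Y)$ in $R/xR$ congruent to $y^p$, which we find by Newton iteration. Lemma~\ref{l:recurrence}(i) now proves (i).

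In case (ii), write $\int\omega_\mu^Q=\sum_j\zeta_jx^j$ with $\zeta_j\in Z_Q\otimes K$. The map $\varphi$ extends to the $x$-adic completions and takes $Z_Q$ to $Z$, where it is given by the root just mentioned. Thus
\[
\Delta^N{\textstyle\int}\varphi(\omega_\mu^Q)=\sum_jx^{pj}\Delta^N\varphi(\zeta_j).
\]
Only the indices $j\leq(\ell+D)/p=d^{O(1)}n'$ contribute to the window, and we compute these $\zeta_j$ directly. For each of them we need $D$ coefficients of $\Delta^N\varphi(\zeta_j)$. These come from the first system above, using Lemma~\ref{l:recurrence}(ii).
\end{proof}

\section{Changing the lift}\label{sec:transport}

To obtain the semilinear operator $F$ we need Proposition~\ref{p:pullback} for $Q=P^\sigma$. But $P^\sigma$ is usually not defined over $\fo$. In this section we express the classes $[\omega_\mu^{P^\sigma}]\in\HMW(U^\sigma)$ in terms of the classes $[\omega_\mu^Q]$ for a lift $Q$ of small height.

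\subsection{Choosing the lift of $\bar P$}

Let $m=\kappa(\delta+1)$, and consider the linear map
\[
\Theta:R_m\oplus R_{m+1}\to R_{m+\delta},\qquad\Theta(f,u)=\Delta f+\Delta\,\partial u-\kappa\Delta'u.
\]
It satisfies
\begin{equation}\label{eq:theta}
\frac{\Theta(f,u)}{\Delta^{\kappa+1}}\,dx=\frac f{\Delta^\kappa}\,dx+d\Bigl(\frac u{\Delta^\kappa}\Bigr).
\end{equation}
In the monomial bases, the entries of $\Theta$ are universal integer polynomials in the coefficients of $P$.

\begin{lemma}\label{l:surjective}
If $\Delta\in K[x]$ is squarefree of degree $\delta$, then $\Theta\otimes K$ is surjective.
\end{lemma}

\begin{proof}
We may work over $\bar K$. As the discriminant is squarefree, $R\otimes\bar K$ is integrally closed. Consider a point above a root $x_0$ of $\Delta$, with ramification index $e$ and local parameter $\tau=(x-x_0)^{1/e}$. The operator $\Delta\partial-\kappa\Delta'$ acts on the corresponding factor of $(R/\Delta R)\otimes\bar K$. It multiplies $\tau^i$ by $\Delta'(x_0)(i/e-\kappa)$, which is nonzero for $0\leq i<e$. Hence it is bijective modulo $\Delta$.

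Given $f_1\in R_{m+\delta}\otimes\bar K$, we can therefore choose $u$ of degree less than $\delta$ in $x$ such that $\Delta$ divides $f_1-\Theta(0,u)$. Then $u$ has total degree at most $m+1$, and the quotient has total degree at most $m$ because $\deg\Delta=\delta$.
\end{proof}

\begin{lemma}\label{l:goodlift}
In time $d^{O(1)}\tO(a\log p)$ we can find a lift $P\in\fo[x,y]$ of height $O(\log(apd))$ for which $\Delta$ is squarefree of degree $\delta$.
\end{lemma}

\begin{proof}
Let $P_0$ be the lift whose coefficients have coordinates in $[0,p)$, and let $P_1=y^d-dy-x^d$. The discriminant of $P_1$ is a nonzero multiple of $\prod_{\zeta^{d-1}=1}(x^d+(d-1)\zeta)$, which is squarefree of degree $\delta$. For $P_0+T(P_1-P_0)$, form the resultant of $\Delta$ and $\Delta'$ with formal degrees $\delta$ and $\delta-1$. It is a polynomial in $T$ of degree $d^{O(1)}$ that does not vanish at $T=1$. We test $T=0,p,2p,\ldots$ until we find a value at which it is nonzero.
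\end{proof}

Fix such a lift. By Lemma~\ref{l:surjective} some maximal minor $\rho$ of $\Theta$ is nonzero at $P$. By Lemma~\ref{l:height}, any such minor satisfies
\[
v_0:=v(\rho(P))\leq d^{O(1)}\log(ap),
\]
so we can find one by elimination at that precision. Since $\rho$ is an integer polynomial in the coefficients, $v(\rho(Q))=v_0$ for every lift $Q$ of $\bar P^\sigma$ congruent to $P^\sigma$ modulo $p^{v_0+1}$.

\subsection{Transport along a pencil}

\begin{lemma}\label{l:pencil}
Let $e\geq2v_0+2$. Let $Q$ and $Q'=Q+p^eG$ be lifts of $\bar P^\sigma$ with $v(\rho(Q))=v_0$. There is a matrix $\mathsf T$ over $W$, congruent to the identity modulo $p^{\lceil e/2\rceil}$, such that
\[
[\omega_\mu^{Q'}]=\sum_\nu\mathsf T_{\mu,\nu}[\omega_\nu^Q]\qquad\text{in }\HMW(U^\sigma).
\]
If $Q$ and $G$ are defined over $\fo$ with height $O(e\log(ap))$, and if $e\leq2n$, then $\mathsf T$ can be computed modulo $p^n$ in time $d^{O(1)}\tO(an\log p)$.
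\end{lemma}

\begin{proof}
Consider the pencil $Q_\tau=Q+\tau G$ and its ring $A_{Q_\tau}$, which is \'etale over $W[\tau,x]$. Let $\partial_\tau$ be the derivation of this ring that kills $x$, so that $\partial_\tau y=-G/(Q_\tau)_y$. As in \eqref{eq:degree}, $\Delta_{Q_\tau}\partial_\tau$ raises total degrees in $x,y$ by at most $\delta$. Hence $\partial_\tau\omega_\mu^{Q_\tau}=f_\mu\,dx/\Delta_{Q_\tau}^{\kappa+1}$ with $f_\mu$ of total degree at most $m+\delta$. Write $\rho(\tau)=\rho(Q_\tau)$. By Cramer's rule $\rho(\tau)f_\mu$ lies in the image of $\Theta$, and \eqref{eq:theta} gives
\begin{equation}\label{eq:GM}
\rho(\tau)\,\partial_\tau\omega_\mu^{Q_\tau}=\sum_\nu M_{\mu,\nu}(\tau)\,\omega_\nu^{Q_\tau}+(\text{exact})
\end{equation}
for a matrix $M$ over $W[\tau]$. We do not need the $\omega_\nu^{Q_\tau}$ to be independent in cohomology.

By \'etaleness there is a unique $W[\tau,x]$-algebra map $A_{Q_\tau}\to A_Q[\![\tau]\!]$ lifting the identity modulo $\tau$. It commutes with both derivations. Write $\sum_j\omega_{\mu,j}\tau^j$ for the image of $\omega_\mu^{Q_\tau}$. The degree estimate above shows that $j!\,\omega_{\mu,j}$, and hence $\omega_{\mu,j}$, lies in $(A_Q)_{\kappa+j}\,dx$. The same estimate applies to the images of $y$ and $1/\Delta_{Q_\tau}$. Setting $\tau=p^e$ therefore gives a map $A_{Q'}^\dagger\to A_Q^\dagger$ lifting the identity of $U^\sigma$. The tail $\sum_{j\geq J}p^{ej}\omega_{\mu,j}$ is $p^{eJ}$ times a differential of growth $\kappa+J$, so its class tends to zero by Proposition~\ref{p:integrate}(i). Thus
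\[
[\omega_\mu^{Q'}]=\sum_jp^{ej}[\omega_{\mu,j}].
\]

Let $\mathsf T(\tau)=\sum\mathsf T_j\tau^j$ be the solution of $\rho\mathsf T'=M\mathsf T$ with $\mathsf T_0=1$. By \eqref{eq:GM}, the series $\sum_j[\omega_{\mu,j}]\tau^j$ satisfy the same differential system, so
\[
[\omega_{\mu,j}]=\sum_\nu(\mathsf T_j)_{\mu,\nu}[\omega_\nu^Q].
\]
The matrix $\mathsf T(p^{v_0}\tau)$ satisfies a differential equation with coefficients in $W[\![\tau]\!]$. It follows that $j!\,p^{jv_0}\mathsf T_j$ is integral, and that
\[
v(p^{ej}\mathsf T_j)\geq j(e-v_0-1)\geq je/2.
\]
We may thus take $\mathsf T=\mathsf T(p^e)$.

Modulo $p^n$, this matrix is the coefficient of $\tau^L$ in $\mathsf T(p^e\tau)/(1-\tau)$, where $L=\lceil2n/e\rceil$. That series satisfies a system with leading coefficient $(1-\tau)\rho(p^e\tau)$, of size and degree $d^{O(1)}$ and of height $h=d^{O(1)}e\log(ap)$. Since $Lh=d^{O(1)}n\log(ap)$, Lemma~\ref{l:recurrence}(i) gives the running time.
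\end{proof}

We also need to apply $\sigma$. Using the modular composition algorithm of Kedlaya and Umans \cite{KU}, any power of $\sigma$ can be evaluated on $W/p^n$ deterministically in time $(an)^{1+\varepsilon}(\log p)^{O(1)}$ \cite{Hub10}.

\begin{proposition}\label{p:transport}
There are a lift $Q\in\fo[x,y]$ of $\bar P^\sigma$, of height $(d\log(ap))^{O(1)}$, and a matrix $\mathsf T$ over $W$ such that
\[
[\omega_\mu^{P^\sigma}]=\sum_\nu\mathsf T_{\mu,\nu}[\omega_\nu^Q].
\]
We can compute $Q$, and $\mathsf T$ modulo $p^n$, in time $(d\log p)^{O(1)}(an)^{1+\varepsilon}$.
\end{proposition}

\begin{proof}
Let $e_j=2^j(2v_0+2)$. Let $Q_j\in\fo[x,y]$ be the polynomial congruent to $P^\sigma$ modulo $p^{e_j}$ whose coefficients have coordinates in $[0,p^{e_j})$. Then $Q_{j+1}=Q_j+p^{e_j}G_j$, where $Q_j$ and $G_j$ have height $O(e_j\log(ap))$.

Take $Q=Q_0$, and let $J$ be least with $e_J\geq2n$. We apply Lemma~\ref{l:pencil} to each step of the sequence $Q_0,\ldots,Q_J,P^\sigma$ and multiply the resulting matrices. The last matrix is the identity modulo $p^n$, so it need not be computed. There are $O(\log n)$ other steps, each taking time $d^{O(1)}\tO(an\log p)$.
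\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{The Frobenius matrix of $U$}\label{ss:setup}

Choose $P$ as in Lemma~\ref{l:goodlift} and $b_1,\ldots,b_r$ as in Proposition~\ref{p:basis}. If $q>\delta$, one of any $\delta+1$ elements of $k$ is not a root of $\bar\Delta$. We translate $x$ by a lift of that element with coordinates in $[0,p)$. This makes $\Delta(0)$ a unit, preserves the modules $R_m$ and $A_N$, and leaves $P$ with height $d^{O(1)}\log(ap)$.

If $q\leq\delta$, such an element exists in an extension $k[\beta]$ of degree $O(\log d)$. We lift the minimal polynomial of $\beta$ to $\fo$ with coordinates in $[0,p)$ and carry out Sections~\ref{sec:windows}--\ref{sec:transport} over $\fo[\beta]$ and $W[\beta]$. The $[b_i]$ remain a basis, and the matrix of $F$ in this basis is unchanged. In this case $p$ and the rank of $\fo[\beta]$ over $\Z$ are $d^{O(1)}$. So heights and the cost of arithmetic, including the evaluation of $\sigma$ by Newton iteration, grow only by a factor $d^{O(1)}$.

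\begin{proposition}\label{p:frobenius}
The matrix of $F$ on $\HMW(U)$ in the basis $[b_i]$ has entries in $p^{-\lambda_0}W$, where $\lambda_0=O(\log(pd))$. It can be computed modulo $p^n$ within the time bound of Theorem~\ref{thmA}, and also within that of Theorem~\ref{thmB}.
\end{proposition}

\begin{proof}
Write $b_i=\sum_\mu b_{i,\mu}\omega_\mu^P$. By definition, $F[b_i]$ is the pullback under relative Frobenius of $\sum_\mu\sigma(b_{i,\mu})[\omega_\mu^{P^\sigma}]$. With $Q$ and $\mathsf T$ as in Proposition~\ref{p:transport}, functoriality gives
\[
F[b_i]=\sum_{\mu,\nu}\sigma(b_{i,\mu})\,\mathsf T_{\mu,\nu}\,[\varphi(\omega_\nu^Q)].
\]
The bound on denominators follows from Proposition~\ref{p:pullback}. For the first time bound, we compute $\mathsf T$ and the $\sigma(b_{i,\mu})$ modulo $p^{n+\lambda_0}$ and use Proposition~\ref{p:pullback}(i). For the second, we take $Q=P^\sigma$ and $\mathsf T=1$ and use Proposition~\ref{p:pullback}(ii).
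\end{proof}

\subsection{Passing from $U$ to $X$}

\begin{proof}[Proof of Theorems~\ref{thmA} and~\ref{thmB}]
We compute the matrix $\mathsf F$ of Proposition~\ref{p:frobenius} to precision
\[
n_2=n+a(d\log p)^{O(1)}.
\]
This is within both time bounds, and each step below loses at most $a(d\log p)^{O(1)}$ digits.

The matrix of $F^a$ is $\mathsf F\,\sigma(\mathsf F)\cdots\sigma^{a-1}(\mathsf F)$. Repeated doubling computes it with $O(\log a)$ matrix products and applications of powers of $\sigma$. Its characteristic polynomial is $\chi_X\chi_S$, where $\chi_X$ is the characteristic polynomial on $\Hcris(X/W)$ and $\chi_S$ is given by \eqref{eq:chiS}. The coefficients are integers of absolute value at most $(2q)^r$, so we obtain $\chi_X$ exactly.

The roots of $\chi_X$ and $\chi_S$ have absolute values $q^{1/2}$ and $q$ respectively. Their resultant is therefore a nonzero integer, of valuation at most $ad^{O(1)}$. Consider the endomorphism
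\[
B=p^{a\lambda_0r}\chi_S(F^a)
\]
of $\Lambda$. Its image lies in $\Hcris(X/W)$, because that submodule is saturated, and contains $p^{a\lambda_0r}\Res(\chi_X,\chi_S)\Hcris(X/W)$. Thus $\Hcris(X/W)$ is the saturation of the image of $B$, and the $2g$ nonzero elementary divisors $p^{e_i}$ of $B$ satisfy $e_i\leq a(d\log p)^{O(1)}$.

Suppose that $B$ is known modulo $p^{n_3}$, with $n_3>\max e_i$. Its Smith normal form gives $u_1,\ldots,u_{2g}\in\Lambda$ such that the vectors $p^{-e_i}Bu_i$ lie in $\Lambda$ and are independent modulo $p$. These vectors form a basis of $\Hcris(X/W)$, and we know them modulo $p^{n_3-\max e_i}$. We obtain the matrix of $F$ in this basis by linear algebra. Finally $V=pF^{-1}$, and since $v(\det F)=g$ the inversion loses only $O(g)$ digits.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:zeta}]
We computed $\chi_X$ in the previous proof, and the zeta function is $T^{2g}\chi_X(1/T)/((1-T)(1-qT))$.

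The group $\Jac(X)(k)[p^\infty]$ is isomorphic to the cokernel of $1-\mathrm{Frob}_q$ on the $p$-adic Tate module of $\Jac(X)(\bar k)$. After extension of scalars to $W(\bar k)$, this Tate module is dual to the slope zero part of $\Hcris(X/W)$, with $\mathrm{Frob}_q$ dual to $F^a$. On the complementary summand $1-F^a$ is invertible. So the invariant factors we want are the nontrivial elementary divisors of $1-F^a$ on $\Hcris(X/W)$. Their product divides $\chi_X(1)\leq(1+\sqrt q)^{2g}$, so it suffices to apply Theorem~\ref{thmA} with $n=O(ga)$.
\end{proof}

\begin{thebibliography}{CMTV21}

\bibitem[BC94]{BC}
F.~Baldassarri and B.~Chiarellotto.
Algebraic versus rigid cohomology with logarithmic coefficients.
In {\em Barsotti Symposium in Algebraic Geometry}. Academic Press, 1994.

\bibitem[Ber84]{Berkowitz}
S.~J. Berkowitz.
On computing the determinant in small parallel time using a small number of processors.
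{\em Inform. Process. Lett.}, 18, 1984.

\bibitem[Ber97]{Berthelot}
P.~Berthelot.
Finitude et puret\'e cohomologique en cohomologie rigide.
{\em Invent. Math.}, 128, 1997.

\bibitem[BEJ13]{BEJ}
A.~Besser, F.-R. Escriva, and R.~de~Jeu.
Frobenius lifts and point counting for smooth curves.
Preprint, 2013.

\bibitem[BM72]{BM}
B.~J. Birch and J.~R. Merriman.
Finiteness theorems for binary forms with given discriminant.
{\em Proc. London Math. Soc.}, 24, 1972.

\bibitem[BGK25]{BGK}
J.~Booher, S.~R. Groen, and J.~Kramer-Miller.
Ekedahl-Oort types of $\Z/2\Z$-covers in characteristic $2$.
arXiv preprint, 2025.

\bibitem[BGS07]{BGS}
A.~Bostan, P.~Gaudry, and \'E.~Schost.
Linear recurrences with polynomial coefficients and application to integer factorization and Cartier--Manin operator.
{\em SIAM J. Comput.}, 36, 2007.

\bibitem[CL09]{CL}
R.~Carls and D.~Lubicz.
A $p$-adic quasi-quadratic time point counting algorithm.
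{\em Int. Math. Res. Not.}, 2009.

\bibitem[CMTV21]{CMTV}
X.~Caruso, M.~Mezzarobba, N.~Takayama, and T.~Vaccon.
Fast evaluation of some $p$-adic transcendental functions.
Preprint, 2021.

\bibitem[CDV06]{CDV}
W.~Castryck, J.~Denef, and F.~Vercauteren.
Computing zeta functions of nondegenerate curves.
{\em Int. Math. Res. Pap.}, 2006.

\bibitem[CT18]{CT}
W.~Castryck and J.~Tuitman.
Point counting on curves using a gonality preserving lift.
{\em Q. J. Math.}, 69, 2018.

\bibitem[CV20]{CV}
W.~Castryck and F.~Vermeulen.
Lifting low-gonal curves for use in Tuitman's algorithm.
In {\em ANTS XIV}, 2020.

\bibitem[CC88]{CC88}
D.~V. Chudnovsky and G.~V. Chudnovsky.
Approximations and complex multiplication according to Ramanujan.
In {\em Ramanujan Revisited}. Academic Press, 1988.

\bibitem[CC90]{CC90}
D.~V. Chudnovsky and G.~V. Chudnovsky.
Computer algebra in the service of mathematical physics and number theory.
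In {\em Computers in Mathematics}. Dekker, 1990.

\bibitem[DV06]{DV}
J.~Denef and F.~Vercauteren.
An extension of Kedlaya's algorithm to hyperelliptic curves in characteristic $2$.
{\em J. Cryptology}, 19, 2006.

\bibitem[Die08]{Diem}
C.~Diem.
{\em On arithmetic and the discrete logarithm problem in class groups of curves}.
Habilitation thesis, Universit\"at Leipzig, 2008.

\bibitem[GS92]{GS}
J.~von~zur Gathen and V.~Shoup.
Computing Frobenius maps and factoring polynomials.
{\em Comput. Complexity}, 2, 1992.

\bibitem[Har02]{Harley}
R.~Harley.
Asymptotically optimal $p$-adic point-counting.
Message to the NMBRTHRY list, 2002.

\bibitem[Har07]{Harvey07}
D.~Harvey.
Kedlaya's algorithm in larger characteristic.
{\em Int. Math. Res. Not.}, 2007.

\bibitem[Har15]{Harvey15}
D.~Harvey.
Computing zeta functions of arithmetic schemes.
{\em Proc. London Math. Soc.}, 111, 2015.

\bibitem[Hes02]{Hess}
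F.~Hess.
Computing Riemann--Roch spaces in algebraic function fields and related topics.
{\em J. Symbolic Comput.}, 33, 2002.

\bibitem[Hub08]{Hub08}
H.~Hubrechts.
Point counting in families of hyperelliptic curves.
{\em Found. Comput. Math.}, 8, 2008.

\bibitem[Hub10]{Hub10}
H.~Hubrechts.
Fast arithmetic in unramified $p$-adic fields.
{\em Finite Fields Appl.}, 16, 2010.

\bibitem[Kat85]{Katz}
N.~M. Katz.
Internal reconstruction of unit-root $F$-crystals via expansion-coefficients.
{\em Ann. Sci. \'Ecole Norm. Sup.}, 18, 1985.

\bibitem[Ked01]{Kedlaya}
K.~S. Kedlaya.
Counting points on hyperelliptic curves using Monsky--Washnitzer cohomology.
{\em J. Ramanujan Math. Soc.}, 16, 2001.

\bibitem[KU11]{KU}
K.~S. Kedlaya and C.~Umans.
Fast polynomial factorization and modular composition.
{\em SIAM J. Comput.}, 40, 2011.

\bibitem[Kyn22]{Kyng}
M.~Kyng.
Computing zeta functions of algebraic curves using Harvey's trace formula.
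{\em Res. Number Theory}, 8, 2022.

\bibitem[Lau04]{Lauder}
A.~G.~B. Lauder.
Deformation theory and the computation of zeta functions.
{\em Proc. London Math. Soc.}, 88, 2004.

\bibitem[LW08]{LW}
A.~G.~B. Lauder and D.~Wan.
Counting points on varieties over finite fields of small characteristic.
In {\em Algorithmic Number Theory}, MSRI Publ. 44, 2008.

\bibitem[LL06]{LL}
R.~Lercier and D.~Lubicz.
A quasi quadratic time algorithm for hyperelliptic curve point counting.
{\em Ramanujan J.}, 12, 2006.

\bibitem[MW68]{MW}
P.~Monsky and G.~Washnitzer.
Formal cohomology: I.
{\em Ann. of Math.}, 88, 1968.

\bibitem[Mum70]{Mumford}
D.~Mumford.
Varieties defined by quadratic equations.
In {\em Questions on Algebraic Varieties}. Cremonese, 1970.

\bibitem[Sat00]{Satoh}
T.~Satoh.
The canonical lift of an ordinary elliptic curve over a finite field and its point counting.
{\em J. Ramanujan Math. Soc.}, 15, 2000.

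\bibitem[Tui17]{Tuitman}
J.~Tuitman.
Counting points on curves using a map to $\mathbf P^1$, II.
{\em Finite Fields Appl.}, 45, 2017.

\end{thebibliography}

\end{document}
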